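\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\hR}{\hat R}
\newcommand{\he}{\hat\eta}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\newcommand{\gt}{\theta}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\newcommand{\heading}[1]{\bigskip\begin{center}\emph{#1}\end{center}\medskip}

\title[Negative but not strongly nonpositive curvature]{Negatively curved manifolds without strongly nonpositive curvature}
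\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge16$ we construct a closed manifold of negative sectional curvature on which no metric has a curvature operator that becomes negative semidefinite after adding a 4-form. For $n\ge17$ the obstruction lies in the fundamental group. It comes from a superrigidity theorem for Cayley hyperbolic manifolds under Thorpe's curvature condition.
\end{abstract}

\maketitle

The sign of the sectional curvature is hard to determine, since it involves the values of a quadratic form on decomposable 2-vectors only. Thorpe \cite{Th} found a way to turn this into linear algebra. A 4-form $\eta$ defines a symmetric endomorphism $\he$ of $\Lambda^2$ whose quadratic form vanishes on decomposable elements, so it can be added to the curvature operator $\hR$ without affecting any sectional curvature. A metric has \emph{strongly positive curvature} if at each point some $\hR+\he$ is positive definite. Strongly nonnegative, strongly negative and strongly nonpositive curvature are defined in the same way. The last condition says that the polynomial $-\ml R(x,y)y,x\mr$ is a sum of squares, see \cite{BKM}.

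\smallskip

The method has a wide reach. In dimension at most 4 it loses no information \cite{Th}. P\"uttmann \cite{Pu} applied it to homogeneous spaces, and Grove, Verdiani and Ziller \cite{GVZ} used an invariant 4-form to prove that a new 7-manifold has positive curvature. Bettiol and Mendes \cite{BM1,BM2,BM3} showed that the strong conditions survive the usual constructions of nonnegative curvature, and recently they have been studied on homotopy spheres as well \cite{LLY}. There are curvature tensors in dimension at least 5 \cite{Zo}, and metrics such as the standard one on the Cayley plane \cite{BM1}, for which the method fails. But these examples leave open the possibility that it succeeds after a change of metric. Bettiol and Mendes asked whether this is always so in positive curvature \cite[Section 6]{BM1}, \cite{BM2}. To our knowledge, for neither sign of the curvature has a manifold been found which separates the ordinary condition from the strong one.

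\smallskip

The purpose of this paper is to settle the question in negative curvature.

\begin{main}\label{A}
In every dimension $n\ge16$ there is a closed manifold with negative sectional curvature which admits no metric of strongly nonpositive curvature.
\end{main}

For $n\ge17$ we prove more: the fundamental group of our example does not embed in the fundamental group of any closed manifold with strongly nonpositive curvature, of whatever dimension. The source of the obstruction is the following rigidity theorem.

\begin{main}\label{B}
Let $N$ be a closed Cayley hyperbolic manifold, and let $X$ be a closed manifold with strongly nonpositive curvature. Then every map $N\to X$ is homotopic either to a constant or to a totally geodesic homothetic immersion. If $X$ has strongly negative curvature, only the first case occurs.
\end{main}

In particular, $N$ itself has no metric of strongly negative curvature, and its locally symmetric metric is, up to scaling and diffeomorphism, the only one with strongly nonpositive curvature.

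\smallskip

The closest earlier results concern other strengthenings of $\sec\le0$. Corlette \cite{Co} proved superrigidity of quaternionic and Cayley hyperbolic manifolds for targets with $\hR\le0$. Mok, Siu and Yeung \cite{MSY} and Jost and Yau \cite{JY} extended this to targets with nonpositive complex sectional curvature. Aravinda and Farrell \cite{AF2} combined superrigidity with exotic smooth structures to obtain negatively curved manifolds that have no metric with $\hR\le0$. These results do not cover Thorpe's condition, and for quaternionic manifolds they cannot be extended to it: such manifolds have strongly negative curvature, which is an open condition (see Remark~\ref{quat}).

\smallskip

We use the Thorpe method in dual form. In \cite{Pu,GVZ} one lists the invariant 4-forms and searches among them for one that works. Here we exploit a representation for which the list is empty. The Bochner formula in our proof is of the type used in \cite{MSY,JY}, and is built from a parallel tensor on the domain. The new point is that on a Cayley manifold one choice of this tensor is both positive semidefinite and orthogonal to all 4-forms, so that the formula does not see the difference between $\hR$ and $\hR+\he$ on the target. The underlying algebraic fact is the one behind \cite[Proposition 3.4]{BM1}. For a different use of 4-forms in the Bochner technique, see \cite{Wi}.

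\smallskip

In dimension 16, Theorem~\ref{A} follows from Theorem~\ref{B} and the exotic Cayley manifolds of \cite{AF1}, by the argument of \cite{AF2}. In higher dimensions we make two closed geodesics of $N$ of different lengths freely homotopic. Relations of this kind were played against superrigidity by Canary, Stover and Tsouvkas \cite{CST} in order to obtain nonlinear hyperbolic groups. We realize such a relation by attaching a negatively curved round handle to $N\times[-1,1]$, and then close up the boundary with Ontaneda's hyperbolization \cite{On}, in the manner of \cite{NP}.

Our method says nothing about dimensions $5\le n\le15$, or about the question of Bettiol and Mendes in positive curvature.

\smallskip

The paper is arranged as follows. Section 1 collects what we need about Cayley manifolds, and Section 2 contains the proof of Theorem~\ref{B}. In Section 3 we describe a nonpositively curved model for the handle, and in Section 4 we perturb it to negative curvature. The closed examples are assembled in Section 5. Two elementary deformation lemmas are proved in the Appendix.

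\section{Cayley manifolds and their curvature operator}

Our conventions are $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and
$$\ml\hR(x\wedge y),z\wedge w\mr=\ml R(x,y)w,z\mr,\qquad \ml\he(x\wedge y),z\wedge w\mr=\eta(x,y,z,w).$$
A skew-symmetric matrix $(\alpha_{ij})$ is identified with the 2-vector $\frac12\sum\alpha_{ij}e_i\wedge e_j$. The first Bianchi identity says that $\tr(\hR\,\he)=0$ for every 4-form $\eta$.

A Cayley hyperbolic manifold is a quotient of the symmetric space $\mathrm{F}_{4(-20)}/\Spin(9)$ by a discrete torsion free subgroup of $\mathrm{F}_{4(-20)}$. It is orientable, has dimension 16 and $\sec<0$. Closed ones exist by \cite{Bo}.

\heading{The holonomy representation.}

The group $\Spin(9)$ acts irreducibly on the tangent space $V=\R^{16}$. We recall the usual description of this action, see e.g.\ \cite{Fr}. There are symmetric matrices $I_1,\dots,I_9$ with $I_aI_b+I_bI_a=2\delta_{ab}\Id$. For $J\subset\{1,\dots,9\}$ let $I_J$ be the product of the $I_a$, $a\in J$, in increasing order. The $I_J$ with $|J|\le4$ form an orthogonal basis of $\operatorname{End}(V)$. They are symmetric for $|J|=0,1,4$ and skew-symmetric for $|J|=2,3$, and those with $|J|=2$ span $\mathfrak{spin}(9)$. Thus
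$$\Lambda^2V=\mathfrak{spin}(9)\oplus\mathfrak m,\qquad \mathfrak m=\operatorname{span}\{I_K\mid |K|=3\}.$$
The curvature operator $\hR_0$ of the symmetric space vanishes on $\mathfrak m$, and by Schur's lemma it is a nonzero multiple of the identity on $\mathfrak{spin}(9)$.

In what follows, $\sum_\alpha$ denotes the sum over the 84 elements $\alpha=I_K$ with $|K|=3$. They all have the same length, so $\sum_\alpha\alpha\otimes\alpha$ is a positive multiple of the orthogonal projection $\Pi$ onto $\mathfrak m$.

\begin{lem}\label{algebra}
\textup{(a)} For every 4-form $\eta$ on $V$ we have $\sum_\alpha\ml\he\alpha,\alpha\mr=0$.

\textup{(b)} For every traceless symmetric endomorphism $S$ of $V$ we have
$$\sum_\alpha\tr(\alpha S\alpha S)\ge4\tr S^2.$$
\end{lem}

\begin{proof}
(a) The projection $\Pi$ is a linear combination of $\Id$ and $\hR_0$. Both satisfy the Bianchi identity, and hence $\tr(\Pi\he)=0$.

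(b) We have $I_KI_J=(-1)^{|K||J|-|K\cap J|}I_JI_K$, and $I_K^2=-\Id$ for $|K|=3$. Therefore $I_KI_JI_K=I_J$ if the two matrices anticommute, and $I_KI_JI_K=-I_J$ if they commute.

If $|J|=1$, they anticommute for the 56 triples $K$ disjoint from $J$ and commute for the other 28. If $|J|=4$, they anticommute when $|K\cap J|$ is odd, which happens for $40+4=44$ triples, and commute for the other 40. The map $S\mapsto\sum_\alpha\alpha S\alpha$ thus has the eigenvalues $28$ and $4$ on traceless symmetric matrices.
\end{proof}

\heading{Two closed geodesics.}

\begin{lem}\label{two}
There is a closed Cayley hyperbolic manifold which contains two disjoint simple closed geodesics of different lengths.
\end{lem}

\begin{proof}
Start with any closed Cayley hyperbolic manifold, with fundamental group $\Gamma$. A shortest closed geodesic in it is simple; let $\gamma\in\Gamma$ represent it. Choose a conjugate $\gamma'$ of $\gamma$ with a different axis, so that $[\gamma,\gamma']\ne1$. Being finitely generated and linear, $\Gamma$ is residually finite. Hence there is a homomorphism $q$ onto a finite group with $q([\gamma,\gamma'])\ne1$. The finite index subgroup $q^{-1}(\ml q(\gamma)\mr)$ contains $\gamma$ but not $\gamma'$. In the corresponding cover, the preimage of our geodesic has one component of degree one and another of larger degree.
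\end{proof}

\section{The Bochner formula and 4-forms}

In this section we prove Theorem~\ref{B}. Since $X$ is closed and has $\sec\le0$, the theorem of Eells and Sampson \cite{ES} shows that the given map is homotopic to a smooth harmonic map $f\colon N\to X$.

In an orthonormal frame write $f_i=df(e_i)$ and $f_{ij}=(\nabla df)(e_i,e_j)$. Let $S^\mu$ be the components of $(f_{ij})$ in an orthonormal basis of $T_{f(p)}X$. These are symmetric matrices, and they are traceless because $f$ is harmonic. The tensor
$$Q_{ijkl}=\sum_\alpha\alpha_{ij}\alpha_{kl}$$
is $\Spin(9)$ invariant, and so defines a parallel tensor field on $N$. With summation over repeated indices, the vector field $Q_{ijkl}\ml f_k,f_{jl}\mr e_i$ has divergence
$$Q_{ijkl}\ml f_{ik},f_{jl}\mr+Q_{ijkl}\ml f_k,(\nabla^2_{e_i,e_j}df)(e_l)\mr .$$
The first term equals $-\sum_\mu\sum_\alpha\tr(\alpha S^\mu\alpha S^\mu)$. Since $Q$ is skew-symmetric in $i,j$, the Ricci identity turns the second into
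$$\tfrac12\,Q_{ijkl}\big\ml f_k\,,\,R^X(f_i,f_j)f_l-df(R^N(e_i,e_j)e_l)\big\mr .$$
The curvature of $N$ drops out, because $\hR_0\alpha=0$ for $\alpha\in\mathfrak m$. What remains is $2\sum_\alpha\ml\hR^Xf_*\alpha,f_*\alpha\mr$. Integrating over $N$ and using Lemma~\ref{algebra}(b), we obtain
\begin{equation}\label{bochner}
2\int_N|\nabla df|^2\ \le\ \int_N\sum_\alpha\ml\hR^Xf_*\alpha,f_*\alpha\mr .
\end{equation}

Now fix $p\in N$ and choose a 4-form $\eta$ at $f(p)$ with $\hR^X+\he\le0$. Lemma~\ref{algebra}(a), applied to $f^*\eta$, gives
\begin{equation}\label{thorpe}
\sum_\alpha\ml\hR^Xf_*\alpha,f_*\alpha\mr=\sum_\alpha\ml(\hR^X+\he)f_*\alpha,f_*\alpha\mr\le0 .
\end{equation}
This is a pointwise statement, so no regularity of $\eta$ is needed. By \eqref{bochner} we have $\nabla df=0$, and equality holds in \eqref{thorpe} everywhere.

The pull back of the metric of $X$ is therefore parallel. As the holonomy of $N$ is irreducible, it equals $c^2g_N$ for a constant $c\ge0$. Thus $f$ is constant or a totally geodesic homothetic immersion. In the second case $f_*\alpha\ne0$ for each $\alpha$, and equality in \eqref{thorpe} shows that $\hR^X+\he$ cannot be negative definite. This proves Theorem~\ref{B}. \qed

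\medskip

\begin{proof}[Proof of Theorem~\ref{A} for $n=16$]
By \cite{AF1} there is a closed manifold $M$ with $\sec<0$ which is homeomorphic, but not diffeomorphic, to a Cayley hyperbolic manifold $N$. Suppose that $M$ has a metric of strongly nonpositive curvature. By Theorem~\ref{B}, a homeomorphism $N\to M$ is homotopic to an immersion. This is a covering map which induces an isomorphism of fundamental groups, and hence a diffeomorphism, a contradiction.
\end{proof}

\begin{rem}\label{quat}
Real, complex and quaternionic hyperbolic manifolds have strongly negative curvature, since their compact duals have strongly positive curvature \cite{BM1}. Applying this to nearby metrics, one sees that Theorem~\ref{B} fails in each of the other rank one geometries.
\end{rem}

\section{A round handle and its metric}

We call a boundary \emph{strictly convex} if its second fundamental form is positive definite, with the sign for which this holds for a Euclidean ball. The next two sections are devoted to the following result, in which $N$ need not be locally symmetric.

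\begin{thm}\label{handle}
Let $N$ be a closed connected orientable manifold of dimension $m\ge4$ with $\sec<0$, and let $\gamma_1,\gamma_2$ be disjoint simple closed geodesics in $N$. Then there is a compact $(m+1)$-manifold $W$ with $\sec<0$ and strictly convex boundary, and a map $\iota\colon N\to W$, such that $\iota\circ\gamma_1$ and $\iota\circ\gamma_2$ are freely homotopic to the same closed geodesic of $W$. The two components of $\partial W$ have fundamental groups $\pi_1(N)$ and $\pi_1(W)$.
\end{thm}

\heading{The metric on $N\times\R$.}

By Lemma~\ref{tube} in the Appendix, we may assume that the metric $g$ of $N$ has constant curvature $-1$ on disjoint tubes $\{r\le3a\}$, where $r$ is the distance to $\gamma_1\cup\gamma_2$ and $a>0$ is small.

Choose a smooth positive function $\rho$ on $N-(\gamma_1\cup\gamma_2)$ with $\rho=\sinh r$ for $r\le3a$. Its Hessian is positive definite for $0<r\le3a$. Hence there is a smooth function $\kappa\ge0$ on $N$, vanishing for $r\le2a$, such that
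\begin{equation}\label{kappa}
\Hess\rho+\kappa\rho\,g>0 .
\end{equation}
We extend $\rho$ across the geodesics by changing it for $r\le\e$, where $\e<a/2$ will be fixed below. Namely, we set $\rho=P(r)$ on the tubes, where $P$ is a smooth even function with
$$P>0,\qquad P''>0,\qquad P(r)=\sinh r\ \text{ for } r\ge\e .$$
On $N\times\R$ we consider the metric
\begin{equation}\label{G}
G=(1+\kappa\rho^2\gt^2)\,g+\rho^2d\gt^2 .
\end{equation}
Notice that over $\{r\ge a\}$ it does not depend on $\e$.

Let $\nu=\partial_\gt/\rho$. Every 2-plane has a basis $X,\ xY+y\nu$ with $X,Y$ orthonormal and tangent to $N$, and $x^2+y^2=1$. At points where $\gt=0$ or $r<2a$, the slice $\gt=\text{const}$ is totally geodesic, and the curvature of this plane is
\begin{equation}\label{sec}
x^2\sec_g(X,Y)-y^2\Big(\frac{\Hess\rho(X,X)}{\rho}+\kappa\Big).
\end{equation}
For $r<2a$ this is the formula for a warped product \cite{BO}. The term $\kappa$ is $\partial_\gt^2G(X,X)/2\rho^2$ at $\gt=0$, and thickens $N$ much as in \cite{An}. By \eqref{kappa} and compactness, there is a $\gt_0>0$, independent of $\e$, such that
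\begin{equation}\label{outside}
\sec_G<0\quad\text{on}\quad\{r\ge a,\ |\gt|\le\gt_0\}.
\end{equation}

On the tubes, $\Hess\rho$ has the eigenvalue $P''$ in the radial direction and $P'\coth r$ in the other directions tangent to the normal discs. Its remaining eigenvalue is $P'\tanh r$. If $X^\perp$ denotes the component of a unit vector $X$ tangent to the normal discs, it follows that
\begin{equation}\label{hess}
\Hess\rho(X,X)\ge c_1\big(|X^\perp|^2+r^2\big)
\end{equation}
for some $c_1>0$. So over $\{r<2a\}$ the only planes without negative curvature are the tangent planes of the flat cylinders $\gamma_i\times\R$. More precisely, let $Z$ be the set of these planes in the Grassmann bundle. By \eqref{sec} and \eqref{hess}, the curvature is at most a negative multiple of $x^2+|X^\perp|^2+r^2$, and hence
\begin{equation}\label{bott}
-\sec_G\ \ge\ c_2\dist(\,\cdot\,,Z)^2\qquad\text{over }\{r<2a\},
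\end{equation}
with $c_2>0$. These constants depend on $P$, but not on the length or the holonomy of $\gamma_i$.

\heading{A convex domain.}

Smooth the function $\sin(\min(\gt,\pi/2))$ by convolution with an even kernel of small support. This gives a nondecreasing function $\psi$ on $[0,\infty)$ with
$$\psi=\lambda\sin\gt\ \text{ near }0,\qquad \psi''+\psi\ge0,\qquad \psi=1\ \text{ for }\gt\ge2,$$
where $\lambda>0$. Let $\beta$ be a smooth function which vanishes for $\gt\ge-2$ and has $\beta''>0$ for $\gt<-2$. We set
$$\Psi(\gt)=\psi(|\gt|)+\beta(\gt),\qquad \Phi=\rho\,\Psi,\qquad W_0=\{\Phi\le c\}\subset N\times\R .$$

We first choose $c$. Over $\{r\ge a\}$ and for small $c$, the boundary of $W_0$ consists of the two graphs $\gt=\pm\arcsin(c/\lambda\rho)$. As $c\to0$ they approach the totally geodesic hypersurface $\gt=0$, with normal velocity of constant length $1/\lambda$. By \eqref{sec}, their second fundamental forms are therefore
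$$\frac c\lambda\Big(\frac{\Hess\rho}\rho+\kappa g\Big)+O(c^2).$$
We fix $c<\sinh(a/2)$ so small that these forms are positive definite and both graphs lie in $\{|\gt|<\gt_0\}$. We then fix $\e$ with $\sinh\e<c$, and the function $P$.

The domain $W_0$ contains $N\times\{0\}$, and $\gt$ is bounded below on it. Its part $\{\gt\ge2\}$ consists of the two solid cylinders $\{\sinh r\le c\}\times[2,\infty)$.

Over $\{r<2a\}$ we have $G=g+\rho^2d\gt^2$, and hence
$$\Hess_G\rho=\Hess\rho+\rho|\nabla\rho|^2d\gt^2,\qquad \Hess_G\gt=-\frac{d\rho\otimes d\gt+d\gt\otimes d\rho}{\rho}.$$
The mixed terms in the Hessian of $\Phi$ cancel, and for $\gt\ne0$ we find
\begin{equation}\label{Phi}
\Hess_G\Phi=\Psi\Hess\rho+\rho\big(\Psi''+|\nabla\rho|^2\Psi\big)d\gt^2 .
\end{equation}
Consider a point of $\{\Phi=c\}$ in this region. There are two cases.

If $\gt\ge-2$, then $0<\Psi\le1$. Thus $\rho\ge c$, so that $r>\e$ and $|\nabla\rho|=\cosh r>1$. Hence $d\Phi\ne0$, and \eqref{Phi} is positive definite.

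If $\gt<-2$, then $\Psi'<0$ and $\Psi''>0$. Again $d\Phi\ne0$, and \eqref{Phi} is positive definite except in the direction of $\gamma_i$ at $r=0$.

Altogether, $\partial W_0$ is smooth, and its second fundamental form $II$ is positive except on the set $Z'$ of lines tangent to the two circles $\partial W_0\cap\{r=0\}$. Regard $II$ as a function on the bundle of tangent lines of $\partial W_0$. By \eqref{hess} and \eqref{Phi}, near $Z'$ we have
\begin{equation}\label{bott2}
II\ \ge\ c_3\dist(\,\cdot\,,Z')^2
\end{equation}
for some $c_3>0$.

\section{Negativity of the curvature}

We now join the two cylindrical ends of $W_0$. Along the way the length and the holonomy of the core circle change slowly, and the length is a strictly convex function.

\heading{Joining the ends.}

Let $g_{\rm hyp}=dr^2+\sinh^2r\,g_{\Sph^{m-2}}$ be the hyperbolic metric on the disc $\{v\in\R^{m-1}\mid r=|v|\le3a\}$. For $\ell>0$ and $\Theta\in\mathfrak{so}(m-1)$, define a metric on the product of $\R/\Z$ with this disc by
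$$h(\ell,\Theta)=\ell^2\cosh^2r\,ds^2+|dv+\Theta v\,ds|^2_{g_{\rm hyp}} .$$
The substitution $w=e^{s\Theta}v$ shows that it has constant curvature $-1$. Since $N$ is orientable, the normal holonomy of $\gamma_i$ lies in $\SO(m-1)$ and is an exponential. We can therefore identify the tube around $\gamma_i$ with some $h(\ell_i,\Theta_i)$, so that $s$ increases along $\gamma_i$.

Choose a smooth positive function $\ell(\tau)$ on $[-1,2]$ with
\begin{equation}\label{ell}
\ell(0)=\ell_1,\qquad \ell(1)=\ell_2,\qquad \ell''>0,\qquad \ell'(0)<0<\ell'(1),
\end{equation}
and put
$$h_\tau=h\big(\ell(\tau),(1-\tau)\Theta_1+\tau\Theta_2\big).$$
Let $\chi(r)$ be a cutoff function which equals $1$ for $r\le a/2$ and $0$ for $r\ge a$. For large $L$ we define on $W_0\cap\{\gt\le L/2\}$ the metric
\begin{equation}\label{GL}
G_L=\begin{cases}
G+\chi(r)\,(h_{\gt/L}-h_0)&\text{over the tube around }\gamma_1,\\
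G+\chi(r)\,(h_{1-\gt/L}-h_1)&\text{over the tube around }\gamma_2,\\
G&\text{elsewhere.}
\end{cases}
\end{equation}
Set $\tau=\gt/L$ over the first tube and $\tau=1-\gt/L$ over the second. On both cylindrical ends we have $r<a/2$, and so
$$G_L=h_\tau+L^2P(r)^2d\tau^2 .$$
Identifying the two faces $\{\gt=L/2\}$ by means of the coordinates $(s,v)$ thus produces a compact manifold $W$ with a smooth metric $G_L$. Let $\iota\colon N\to W$ be the inclusion of $N\times\{0\}$.

The involution $\sigma(s,v,\gt)=(s,-v,\gt)$ is an isometry of $G$ and of $G_L$ over $\{r<2a\}$, and it preserves the boundary. Its fixed point set in $W$ is the annulus $\Sigma=\{r=0\}$. Hence $\Sigma$ is totally geodesic, with induced metric
\begin{equation}\label{annulus}
\ell(\tau)^2ds^2+L^2P(0)^2d\tau^2 .
\end{equation}
By \eqref{ell}, its Gauss curvature $-\ell''/(L^2P(0)^2\ell)$ is negative. Its two boundary circles lie in $\{\tau<0\}$ and $\{\tau>1\}$, where $\ell$ increases in the outward direction, and so they are strictly convex in $\Sigma$.

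\heading{Proof of Theorem~\ref{handle}.}

We use the following observation twice. Let $F_0$ be a smooth function on a compact region which vanishes on a submanifold $Z$ and satisfies $F_0\ge c'\dist(\,\cdot\,,Z)^2$ with $c'>0$. Let $\sigma$ be an involution of a fixed neighborhood of $Z$ whose fixed point set is $Z$.

\smallskip

\noindent$(*)$\quad \emph{If $F$ is $\sigma$-invariant on this neighborhood, positive on $Z$, and sufficiently $C^2$ close to $F_0$, then $F>0$.}

\smallskip

\noindent To see this, take tubular coordinates with $\sigma(z,w)=(z,-w)$. Invariance gives $\partial_wF(z,0)=0$. The Hessian of $F_0$ in $w$ is positive definite on a fixed neighborhood of $Z$, and hence so is that of $F$. Thus $F(z,w)\ge F(z,0)>0$ there. Outside this neighborhood $F_0$ has a positive lower bound, which proves $(*)$.

\smallskip

On the compact set $W_0\cap\{\gt\le4\}$, the metric $G_L$ differs from $G$ by $O(1/L)$ in the $C^4$ norm. On the rest of the handle, consider a segment of length $2$ in the variable $\gt$, centered at a level $\tau_*\in[0,1]$. There $G_L$ differs by $O(1/L)$ in the $C^4$ norm from $h_{\tau_*}+P(r)^2d\gt^2$. The computations of Section 3 apply to these comparison metrics, and all estimates are uniform in $\tau_*$.

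Apply $(*)$ on each of these pieces to $F=-\sec_{G_L}$, with the involution induced by $\sigma$ on the Grassmann bundle. The set $Z$ of planes tangent to $\Sigma$ is a component of its fixed point set. The required lower bound for the comparison metrics follows from \eqref{outside} and \eqref{bott}. On $Z$ we have $F>0$, since $\Sigma$ is totally geodesic and negatively curved. It follows that $\sec_{G_L}<0$ for large $L$.

Next apply $(*)$ to the second fundamental form of $\partial W$, with $Z'$ in place of $Z$. The lower bound is given by \eqref{bott2} and by strict convexity elsewhere. Along $\partial\Sigma$ the unit normal of $\partial W$ is fixed by $\sigma$, hence tangent to $\Sigma$. So on $Z'$ the second fundamental form is the geodesic curvature of $\partial\Sigma$ in $\Sigma$, which is positive. Thus $\partial W$ is strictly convex for large $L$.

The curves $\iota\circ\gamma_1$ and $\iota\circ\gamma_2$ are the circles $\tau=0$ and $\tau=1$ in $\Sigma$. Both are freely homotopic to the circle on which $\ell'=0$, and by \eqref{annulus} this is a closed geodesic of $W$.

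Finally, $W$ is obtained from $N\times[-1,1]$ by attaching $\Sph^1\times\Disc^{m-1}\times[0,1]$ along the two tubes in $N\times\{1\}$. One boundary component is $N$. The other is obtained from $N$ by removing the tubes and inserting $\Sph^1\times\Sph^{m-2}\times[0,1]$. Since $m\ge4$, van Kampen's theorem shows that its fundamental group, like that of $W$, is the HNN extension of $\pi_1(N)$ which conjugates $\gamma_1$ to $\gamma_2$. \qed

\section{The closed examples}

To pass to closed manifolds we need Ontaneda's smoothing of relative strict hyperbolization. The following is what is constructed in \cite[Section 11]{On}, at the stage before a cusp is attached. See \cite{Be,NP} for other applications of this construction.

\begin{thm}[Ontaneda]\label{ontaneda}
Let $(B,h)$ be a closed Riemannian manifold, possibly disconnected, which bounds a compact smooth manifold. Assume that the fundamental group of each component has trivial Whitehead group. Then for arbitrarily large $t_1$ there is a compact manifold $Y$ with $\sec<0$ and boundary $B$, in which $\partial Y=\{t_1\}\times B$ has a collar isometric to $[t_1,t_1+1]\times B$ with the metric $dt^2+e^{2t}h$.
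\end{thm}

\begin{lem}\label{close}
Let $W$ be a compact connected manifold with $\sec<0$ and strictly convex boundary. Assume that each boundary component has a torsion free word hyperbolic fundamental group. Then, after scaling, $W$ embeds isometrically in a closed manifold of the same dimension with $\sec<0$.
\end{lem}

\begin{proof}
The manifold $B=\partial W$ bounds, and the Whitehead groups of its components vanish by \cite{BLR}. By Lemma~\ref{collar}, a multiple of the metric on $W$ extends with $\sec<0$ to an infinite collar, on which it eventually has the form $dt^2+e^{2t}h$. Cut off the collar at a large $t_1$ and attach the manifold $Y$ of Theorem~\ref{ontaneda}.
\end{proof}

The remaining cases of Theorem~\ref{A} are contained in the following statement.

\begin{thm}
For every $n\ge17$ there is a closed $n$-manifold $M$ with $\sec<0$ such that $\pi_1(M)$ does not embed in the fundamental group of any closed manifold with strongly nonpositive curvature.
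\end{thm}

\begin{proof}
Let $N$ and $\gamma_1,\gamma_2$ be as in Lemma~\ref{two}, with lengths $\ell_1\ne\ell_2$ in the locally symmetric metric. Let $W$ be given by Theorem~\ref{handle}. The fundamental group of a compact negatively curved manifold with convex or empty boundary is torsion free and word hyperbolic. Lemma~\ref{close} therefore applies, and embeds $W$ in a closed negatively curved manifold $M^{17}$.

If $(M^n,g)$ has been constructed, the metric $dt^2+\cosh^2t\,g$ on $[-1,1]\times M^n$ has $\sec<0$ and strictly convex boundary, and $\{0\}\times M^n$ is totally geodesic. Lemma~\ref{close} then gives $M^{n+1}$.

For each $M=M^n$ we thus have a map $\iota\colon N\to M$ such that $\iota\circ\gamma_1$ and $\iota\circ\gamma_2$ are freely homotopic to one closed geodesic of $M$. As $M$ is negatively curved, they are not null homotopic.

Suppose that $\pi_1(M)$ embeds in $\pi_1(X)$, where $X$ is closed and has strongly nonpositive curvature. Since $X$ is aspherical, the composition $\pi_1(N)\to\pi_1(M)\to\pi_1(X)$ is induced by a map $f\colon N\to X$. The loops $f\circ\gamma_1$ and $f\circ\gamma_2$ are freely homotopic and not null homotopic. By Theorem~\ref{B}, applied to the locally symmetric metric on $N$, we may assume that $f$ is a totally geodesic immersion which multiplies lengths by a constant $c>0$. The two loops are then closed geodesics of lengths $c\ell_1\ne c\ell_2$. This is impossible, because in nonpositive curvature every closed geodesic minimizes length in its free homotopy class.
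\end{proof}

\section{Appendix}

\heading{Hyperbolic tubes.}

The first lemma is a simple instance of local flexibility, compare \cite{BH}.

\begin{lem}\label{tube}
Let $\gamma$ be a simple closed geodesic in a manifold $(N,g)$ with $\sec<0$. One can change $g$ in an arbitrarily small neighborhood of $\gamma$, keeping $\sec<0$, so that $\gamma$ remains a geodesic and the curvature is $-1$ near $\gamma$.
\end{lem}

\begin{proof}
In Fermi coordinates $(s,w)$ along $\gamma$, with respect to a parallel frame and with $r=|w|$, set $h=\cosh^2r\,ds^2+g_{\rm hyp}$. This is well defined near $\gamma$, since $g_{\rm hyp}$ is invariant under the holonomy. Both $g$ and $h$ are Euclidean up to $O(r^2)$ in these coordinates.

Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta$ put
$$\zeta_\delta(r)=\zeta(\log r/\log\delta),\qquad g_\delta=g+\zeta_\delta\,(h-g).$$
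Then $g_\delta=h$ for $r\le\delta^2$ and $g_\delta=g$ for $r\ge\delta$. Moreover $|r\zeta_\delta'|+|r^2\zeta_\delta''|=O(1/|\log\delta|)$. So on $\{r\le\delta\}$ the first derivatives of $g_\delta$ are $O(\delta)$, and its second derivatives are $(1-\zeta_\delta)\partial^2g+\zeta_\delta\,\partial^2h+o(1)$. Its curvature tensor is therefore $(1-\zeta_\delta)R_g+\zeta_\delta R_h+o(1)$, uniformly as $\delta\to0$. This has negative sectional curvature for small $\delta$.
\end{proof}

\heading{Warped collars.}

Extensions across a convex boundary of the following kind are known, compare \cite{PV}. We include a proof of the form used above.

\begin{lem}\label{collar}
Let $W$ be compact with $\sec<0$ and strictly convex boundary $B$. After scaling, the metric extends with $\sec<0$ to $W\cup([0,\infty)\times B)$ so that it equals $dt^2+e^{2t}h$ for large $t$, where $h$ is a metric on $B$.
\end{lem}

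\begin{proof}
Extend the metric smoothly to the form $dt^2+g_t$ on $[0,\infty)\times B$. For a small $\delta>0$ we can arrange that $g_t$ is constant for $t\ge3\delta$, and that on $[0,2\delta]$ the curvature is negative and the shape operator $S=\frac12g_t^{-1}g_t'$ is positive definite.

Consider the metric $dt^2+u(t)^2g_t$, and put $k=u'/u$. Let $X,Y$ be $g_t$-orthonormal and $x^2+y^2=1$. By the Gauss, Codazzi and Riccati equations, the plane spanned by $X/u$ and $xY/u+y\,\partial_t$ has curvature
\begin{equation}\label{warp}
x^2\Big(\frac K{u^2}-D(S+k)\Big)+\frac{2xy}{u}\,C-y^2\Big(\ml(S'+S^2+2kS)X,X\mr+\frac{u''}u\Big).
\end{equation}
Here $K=\sec_{g_t}(X,Y)$, $D(S)=\ml SX,X\mr\ml SY,Y\mr-\ml SX,Y\mr^2$, and $C$ is the Codazzi term of $dt^2+g_t$, which does not depend on $u$.

Choose a smooth convex function $u$ with $u=1$ near $t=0$ and $u=e^{\Lambda(t-\delta)}$ for $t\ge2\delta$. Then $u\ge1$ and $k\ge0$. On $[0,2\delta]$ we have $D(S+k)\ge D(S)\ge D(S)/u^2$. So \eqref{warp} is at most the value at $(x/u,y)$ of the corresponding quadratic form for $dt^2+g_t$, and is thus negative. For $t\ge2\delta$ we have $k=\Lambda$ and $u''/u=\Lambda^2$, so that \eqref{warp} equals $-\Lambda^2+O(\Lambda)$ uniformly. This is negative for large $\Lambda$. Multiplying the metric by $\Lambda^2$ and replacing $\Lambda t$ by $t$ gives the stated form.
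\end{proof}

\end{document}
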